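\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\lf}{\mathrm{left}}
\newcommand{\rf}{\mathrm{right}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\ent}{\mathrm{in}}
\newcommand{\eps}{\varepsilon}

\title{A Quasi-Polynomial Time Approximation Scheme for\\ Shortest Disjoint Paths with Terminals on Few Faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shortest disjoint paths problem asks for vertex-disjoint paths of minimum total length between $k$ given pairs of terminals. Colin de Verdière and Schrijver [TALG 2011] asked how hard it is in planar graphs when the terminals lie on one face, on two faces, or on any fixed number of faces. The published algorithms either take time exponential in $k$ or require the terminals to appear in a special order. For arbitrary $k$ and an arbitrary order, no approximation guarantee seems to have been known, even for one face.

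We show that, in undirected planar graphs, all these cases admit a deterministic $(1+\eps)$-approximation in quasi-polynomial time, with $k$ part of the input. The proof goes through a second result, a quasi-polynomial time approximation scheme for weighted Min 2-CNF Deletion on planar formulas.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with non-negative integer edge lengths, and let $s_1,t_1,\dots,s_k,t_k$ be distinct vertices, called \textit{terminals}. A \textit{solution} is a family of vertex-disjoint paths $P_1,\dots,P_k$ where $P_i$ joins $s_i$ to $t_i$. The \textit{Shortest Disjoint Paths Problem} asks for a solution of minimum total length. For fixed $k$, the existence of a solution can be tested in polynomial time \cite{RS}. For fixed $k$, the optimisation problem was solved by Björklund and Husfeldt \cite{BH} when $k=2$, and very recently by Zhao and Xiao \cite{ZX} in general, with an exponent $2^{O(k^2)}$.

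When $k$ is part of the input, finding any solution is NP-hard even in planar graphs \cite{Lynch}, so no approximation is possible. This obstacle disappears if the terminals are covered by a fixed number of faces, where a solution can be found in polynomial time \cite{Sch91}. Much less is known about finding a short one. There are polynomial algorithms when the terminals lie on one face in the order $s_1,\dots,s_k,t_k,\dots,t_1$ \cite{HP}, and when the $s_i$ lie on one face and the $t_i$ on another \cite{CS}.

In the latter paper, Colin de Verdière and Schrijver asked for the complexity of three further cases: one face with an arbitrary order, two faces with arbitrary pairs, and a fixed number of faces. For one face, Kobayashi and Sommer \cite{KS} solved the case $k\le 3$, and Borradaile, Nayyeri and Zafarani \cite{BNZ} treated the order $s_1,t_1,\dots,s_k,t_k$. Datta, Iyer, Kulkarni and Mukherjee \cite{DIKM} handled every order in time $4^kn^{O(1)}$, for polynomially bounded lengths. We are not aware of any non-trivial approximation guarantee for arbitrary $k$ and arbitrary order. We obtain an approximation scheme in all three cases.

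\begin{theorem}\label{thm:paths}
There is a deterministic algorithm that takes $\eps\in(0,1]$ and an instance of size $N$ on an undirected plane graph whose terminals are covered by $f$ given faces, and runs in time $N^{O(f^2+\eps^{-1}\log^2N)}$. It either reports correctly that there is no solution, or returns a solution of length at most $1+\eps$ times the optimum.
\end{theorem}

In particular, none of these cases is APX-hard unless every problem in NP can be solved in quasi-polynomial time. Theorem \ref{thm:paths} concerns approximation only. We do not decide whether an exact polynomial algorithm exists, and our proof does not apply to digraphs.

The main ingredient is a result on satisfiability. A \textit{formula} is a set of clauses with one or two literals, each with a positive integer weight. It is \textit{planar} if the graph on its variables, in which two variables are adjacent when they share a clause, is planar. The \textit{cost} of an assignment is the total weight of the clauses that it falsifies, and \textit{Min 2-CNF Deletion} is the problem of minimising the cost.

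\begin{theorem}\label{thm:sat}
There is a deterministic algorithm that takes $\eps\in(0,1]$ and a planar formula of size $N$, runs in time $N^{O(\eps^{-1}\log^2N)}$, and returns an assignment of cost at most $1+\eps$ times the optimum.
\end{theorem}

For general formulas, an $O(\sqrt{\log n})$-approximation is known \cite{ACMM}. For planar formulas, Baker's technique \cite{Baker,KM} approximates the weight of the \textit{satisfied} clauses. Its error is proportional to the total weight, which can be arbitrarily larger than the minimum cost, so it does not give Theorem \ref{thm:sat}.

\section{Preliminaries}

We start by normalising the instance of Theorem \ref{thm:paths}. We can assume that $G$ is simple and, by treating its components separately, connected. We can also assume that $1/\eps\le N$, as otherwise exhaustive search is fast enough. Let $H_1,\dots,H_f$ be the given faces. We attach to each terminal a new leaf, drawn in one of these faces, by an edge of length $0$, and let this leaf be the terminal instead.

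Let $n$ be the resulting number of vertices. We replace each length $\ell(e)$ by $\lceil 4n/\eps\rceil\ell(e)+1$. A $(1+\eps/2)$-approximation for the new lengths has old length less than $(1+\eps/2)\OPT+\eps/2$, and so it is a $(1+\eps)$-approximation by integrality. Hence we assume from now on that \textit{all lengths are positive and all terminals are leaves}. We write $\OPT$ for the optimum, and $\ell(E)$ for the sum of all lengths.

We encode solutions in a free group, as in the work of Schrijver \cite{Sch94}. Let $\Gamma$ be the free group on $g_1,\dots,g_k$. Orient the edges of $G$ arbitrarily, and let $\lf(e)$ and $\rf(e)$ be the faces on the two sides of $e$. A \textit{labelling} is a map $\varphi:E(G)\to\Gamma$. A solution $\mathcal P$ defines a labelling $\psi_{\mathcal P}$: an edge gets $g_i$ if $P_i$ traverses it forwards, $g_i^{-1}$ if $P_i$ traverses it backwards, and $1$ if it is unused.

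For a vertex $v$, let $e_1,\dots,e_m$ be its edges in clockwise order, with cyclic indices. Let $\sigma_j=1$ if $e_j$ leaves $v$ and $\sigma_j=-1$ otherwise. The $j$-th \textit{corner} of $v$ lies between $e_j$ and $e_{j+1}$, and we denote its face by $F_j$. A labelling is a \textit{flow} if $\varphi(e_1)^{\sigma_1}\cdots\varphi(e_m)^{\sigma_m}$ equals $1$ at each non-terminal vertex, is conjugate to $g_i$ at $s_i$, and is conjugate to $g_i^{-1}$ at $t_i$. For a map $x$ from the faces to $\Gamma$ with $x(H_1)=1$, put
\[
\varphi^x(e)=x(\lf(e))^{-1}\,\varphi(e)\,x(\rf(e)).
\]
The labellings $\varphi$ and $\varphi^x$ are called \textit{homologous}. This is an equivalence relation, and it preserves flows because the product around a vertex is only conjugated.

Let $T$ be the Cayley tree of $\Gamma$, with edges $\{g,gg_i\}$, viewed as a metric tree with edges of length $1$ and distance $d$. The group acts on $T$ by left multiplication, preserving distances and vertices. A \textit{potential} is a map $x$ that sends each face to a vertex of $T$ or to the midpoint of an edge of $T$, with $x(H_1)=1$. It is \textit{integral} if all its values are vertices. Given a flow $\varphi$, the \textit{value} of the $j$-th corner of a non-terminal vertex $v$ is
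\[
\xi_{v,j}(x)=\varphi(e_1)^{\sigma_1}\cdots\varphi(e_j)^{\sigma_j}\,x(F_j).
\]
If $x$ is integral, then $\xi_{v,j-1}(x)^{-1}\xi_{v,j}(x)=\varphi^x(e_j)^{\sigma_j}$ for all $j$, cyclically. We call $x$ \textit{admissible} if, at every non-terminal vertex, the corner values are pairwise at distance at most $1$. With $M=2\ell(E)+1$, we define
\[
c(x)=\sum_{e}\ell(e)\,d\big(x(\lf(e)),\varphi(e)x(\rf(e))\big)+M\sum_{v}\sum_{j<j'}\max\big\{0,\,d(\xi_{v,j}(x),\xi_{v,j'}(x))-1\big\},
\]
where $v$ ranges over the non-terminal vertices. A potential with $c(x)\le\ell(E)$ is admissible.

\begin{lemma}\label{lem:extract}
Let $\varphi$ be a flow.
\begin{itemize}
\item If $x$ is integral and admissible, then the edges $e$ with $\varphi^x(e)\neq1$ have total length $c(x)$ and contain a solution, which can be found in polynomial time.
\item If $\varphi^x=\psi_{\mathcal P}$ for a solution $\mathcal P$, then $x$ is admissible and $c(x)$ is the length of $\mathcal P$.
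\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be integral and admissible. As $T$ has no triangle, the corner values at a non-terminal vertex are all equal or are the two ends of one edge of $T$. So the elements $\varphi^x(e_j)^{\sigma_j}$ different from $1$ alternate between $g_i$ and $g_i^{-1}$, for a single $i$. Every edge has a non-terminal end, so every label has word length at most $1$, which gives the total length.

Reverse the edges with a label $g_i^{-1}$ and invert their labels. Let $D_i$ be the digraph of the edges labelled $g_i$. The $D_i$ are vertex-disjoint, and in-degree equals out-degree at each non-terminal vertex. The only conjugate of $g_i$ of word length at most $1$ is $g_i$. Hence $D_i$ has one arc leaving $s_i$, one arc entering $t_i$, and no other terminal. It therefore contains an $(s_i,t_i)$-path.

For the second item, a non-terminal vertex sees either no non-trivial label, or exactly one $g_i$ and one $g_i^{-1}$. Its corners thus take one value or two adjacent values.
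\end{proof}

The next lemma allows us to guess the homology class. It is a variant, for unbounded $k$, of the enumeration in \cite{Sch94}.

\begin{lemma}\label{lem:enum}
In time $n^{O(f^2)}$ one can list flows, whose labels are words of polynomial length, such that for every solution $\mathcal P$ one of them is homologous to $\psi_{\mathcal P}$.
\end{lemma}

\begin{proof}
Remove from each $H_j$ an open disc whose boundary meets $G$ exactly in the terminals drawn in $H_j$. Let $\Sigma$ be the rest of the sphere. Draw the dual graph $G^*$ with the vertex $H_j$ inside the $j$-th disc. A \textit{system} is a family of disjoint simple curves $C_1,\dots,C_k$ in $\Sigma$, with $C_i$ running from $s_i$ to $t_i$, in general position with respect to $G^*$. It defines a labelling: follow the edge dual to $e$ from $\lf(e)$ to $\rf(e)$, and write $g_i$ or $g_i^{-1}$ at each crossing with $C_i$, according to its direction. A solution $\mathcal P$ is a system with labelling $\psi_{\mathcal P}$.

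Systems that are isotopic in $\Sigma$, with the boundary fixed, have homologous labellings. Indeed, creating or removing two consecutive opposite crossings changes no label. Moving $C_i$ over a dual vertex $F$ replaces $\varphi$ by $\varphi^x$, where $x(F)=g_i^{\pm1}$ and $x=1$ elsewhere, and here $F\neq H_1$. So it is enough to list a system from each isotopy class that contains a solution.

Take a spanning tree of $G^*$ rooted at $H_1$. Join the boundary circle of each $H_j$, $j\geq 2$, to that of its nearest proper ancestor among $H_1,\dots,H_f$, by an arc that follows the tree and avoids the terminals. Overlapping arcs are drawn side by side. This gives $f-1$ disjoint \textit{cuts}, each crossing each edge of $G$ at most once, which open $\Sigma$ into a disc $\Pi$. The boundary of $\Pi$ has $O(f)$ \textit{sides}, which are copies of cuts and segments of $\partial\Sigma$. If $f=1$, we obtain a single side by choosing a base point.

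Given a solution, take an isotopic system with the fewest crossings with the cuts. There are $O(fn)$ of them. In $\Pi$ the system is a non-crossing family of chords. It is determined up to isotopy by the word of opening and closing brackets that the chords form along $\partial\Pi$, starting from an end of a side. Call a chord \textit{short} if its two ends are on the same side. By minimality this side is not a cut, so a short chord is a whole curve $C_i$. Let $I$ be the set of these indices $i$. When the short chords are deleted, each side carries some closing brackets followed by some opening brackets. The word is therefore determined by $I$ and two integers per side.

\begin{claim}
The set $I$ belongs to a list of at most $(k+1)^{f^2}$ sets, which can be computed without knowing the solution.
\end{claim}

\begin{proof}
Let $J$ be the set of indices $i$ such that $s_i$ and $t_i$ are on the same side, and let $S_i$ be the part of this side between them. For $i\in J$, the curve $C_i$ separates $\Sigma$. Let $R_i$ be the part containing $S_i$. If $i\in I$, then $R_i$ is a disc. Conversely, suppose that $R_i$ is a disc. No cut ends in $S_i$, so a cut meeting $R_i$ would form a bigon with $C_i$, contrary to minimality. Thus $J\setminus I$ consists of those $i\in J$ for which $R_i$ contains a whole boundary circle.

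For two indices of $J$ on the same circle, the segments $S_i$ are nested or disjoint, and the regions $R_i$ are nested or disjoint accordingly. Fix two circles, and consider the $i\in J$ on the first one for which $R_i$ contains the second one. This set is empty or of the form $\{i\in J:S_i\supseteq S_{i_0}\}$. There are at most $k+1$ choices for each ordered pair of circles.
\end{proof}

We try all $n^{O(f^2)}$ words. For each one we draw the chords close to $\partial\Pi$, so that they cross $G^*$ polynomially many times, and glue the cuts back. If the result is a system whose labelling is a flow, we output this flow.
\end{proof}

It remains to minimise $c$ approximately over integral potentials. In Section \ref{sec:half} we use the convexity of $c$ to leave only two candidate values for each face, which will turn the problem into a planar formula. Section \ref{sec:walls} contains the tools for Theorem \ref{thm:sat}. There the aim is a balanced separator on which a good assignment is easy to describe. It will consist of a few sets that can be reset cheaply to a known assignment, and of three walks that split into few pieces on which the optimal assignment is constant. It is then enough to guess the ends of these pieces.

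\section{Half-integral potentials}\label{sec:half}

Throughout this section, $\varphi$ is a fixed flow with labels of polynomial length. The operations and arguments below come from Hirai's theory of L-extendable functions on trees \cite{Hirai}. We include proofs, since our tree is infinite and our terms involve the action of $\Gamma$.

Let $p,q$ be vertices or midpoints of $T$, and let $m$ be the middle of the segment between them. If $m$ is a vertex or a midpoint, put $p\bullet q=p\circ q=m$. Otherwise $m$ is a \textit{quarter point}, at distance $1/4$ from one vertex and from one midpoint. We then let $p\bullet q$ be this vertex and $p\circ q$ be this midpoint. Both operations commute with the action of $\Gamma$. We apply them to potentials face by face.

\begin{lemma}\label{lem:mid}
For all potentials $x,y$ we have $c(x\bullet y)+c(x\circ y)\le c(x)+c(y)$. The same inequality holds for each term of $c$.
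\end{lemma}

\begin{proof}
It suffices to show, for $h(t)=t$ and for $h(t)=\max\{0,t-1\}$, that
\[
h\big(d(p\bullet q,p'\bullet q')\big)+h\big(d(p\circ q,p'\circ q')\big)\le h(d(p,p'))+h(d(q,q')).
\]
Let $m$ be the middle of $[p,q]$ and $m'$ that of $[p',q']$. The distance of a tree is convex, so $2d(m,m')\le d(p,p')+d(q,q')$. As $h$ is convex and non-decreasing, the right-hand side is at least $2h(d(m,m'))$.

If $m=m'$, the left-hand side is zero. Otherwise, if $m$ is a quarter point, one operation moves it by $1/4$ towards $m'$ and the other by $1/4$ away from $m'$. The same holds for $m'$, and two distinct quarter points are at distance at least $1/2$. The two distances on the left are therefore $d(m,m')\pm a$ with $a\in\{0,1/4,1/2\}$, and both are multiples of $1/2$. If $a=1/2$, then $m$ and $m'$ are both quarter points, so $p\bullet q$ and $p'\bullet q'$ are vertices and both distances are integers. In every case the two distances lie in an interval between consecutive integers, on which $h$ is affine. The left-hand side thus equals $2h(d(m,m'))$.
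\end{proof}

We need one algorithmic result. On $\{0,1,\dots,q\}$, define $a\sqcap a=a\sqcup a=a$, and $a\sqcap b=0$ for $a\ne b$. Put $a\sqcup0=0\sqcup a=a$, and $a\sqcup b=0$ when $a,b$ are distinct and non-zero. A function $g$ is \textit{$q$-submodular} if $g(a\sqcap b)+g(a\sqcup b)\le g(a)+g(b)$, with the operations applied coordinatewise. Consider a sum of rational-valued $q$-submodular functions, each of at most two variables and given by its table of values. Its minimum equals the value of the basic linear programming relaxation \cite{KTZ}. Fixing a variable preserves $q$-submodularity, so a minimiser can be found in time polynomial in $q$ and in the size of the tables.

\begin{lemma}\label{lem:relax}
A potential $x^*$ minimising $c$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Let $x_0$ be the constant potential $1$. Then $c(x_0)/M$ is polynomially bounded. If $c(x)\le c(x_0)$ and $e$ separates two distinct faces, the second sum in $c$ gives $d(x(\lf(e)),\varphi(e)x(\rf(e)))\le1+c(x_0)/M$. As $x(H_1)=1$ and the dual graph is connected, all values of $x$ lie within some polynomially bounded distance $D\geq1$ of $1$.

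A move of the \textit{first kind} sends some values that are vertices to adjacent midpoints. A move of the \textit{second kind} sends some values that are midpoints to adjacent vertices. Denote the current value of a face by $0$, and its possible new values by $1,\dots,q$, where $q=2k$ for the first kind and $q=2$ for the second. Then $(\bullet,\circ)$ acts as $(\sqcap,\sqcup)$ for the first kind and as $(\sqcup,\sqcap)$ for the second. By Lemma \ref{lem:mid}, a best move can be found in polynomial time. We start from $x_0$ and apply best moves as long as they decrease $c$.

Let $x$ be the current potential and $y_0$ a minimiser. Let $y_{t+1}$ be the cheaper of $x\bullet y_t$ and $x\circ y_t$. By Lemma \ref{lem:mid}, $c(x)-c(y_{t+1})\ge(c(x)-c(y_t))/2$. The number $\delta_t=\max_Fd(x(F),y_t(F))$ satisfies $\delta_0\le 2D$ and $\delta_{t+1}\le\delta_t/2+1/4$. For $t=\lceil\log_2 8D\rceil$ we get $\delta_t\le3/4$, hence $\delta_t\le1/2$. Then $y_{t+1}$ is obtained from $x$ by one move. So a best move reduces the gap to the minimum by at least a $1/(32D)$ fraction. The values of $c$ are multiples of $1/2$, so the minimum is reached after polynomially many moves.
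\end{proof}

A \textit{rounding} of $x^*$ is an integral potential obtained by replacing each midpoint value by one of the two ends of its edge.

\begin{lemma}\label{lem:persist}
For every integral potential $y_0$, some rounding $y$ of $x^*$ satisfies $c(y)\le c(y_0)$.
\end{lemma}

\begin{proof}
Put $y_{t+1}=x^*\bullet y_t$. Since $c(x^*\circ y_t)\ge c(x^*)$, Lemma \ref{lem:mid} gives $c(y_{t+1})\le c(y_t)$. For each face $F$, the distance from $y_t(F)$ to $x^*(F)$ decreases until it is at most $1/2$, and then stays at most $1/2$. If $x^*(F)$ is a vertex, one more step gives $y_t(F)=x^*(F)$. If $x^*(F)$ is a midpoint, then $y_t(F)$ is a vertex for all $t$, because the middle of a segment between a vertex and a midpoint is a quarter point. Hence $y_t$ is a rounding for large $t$.
\end{proof}

\section{Walls}\label{sec:walls}

We now turn to formulas. In this section we fix an integer $L\geq1$ and a planar formula on a set $V$ of $n\geq3$ variables, in which identical clauses have been merged. Let $\Delta$ be a plane triangulation on $V$ containing the graph of the formula. We identify an assignment with its set $Y$ of true variables, and we assume that $B=\cost(\emptyset)$ is positive. Thus $B$ is the total weight of the \textit{positive} clauses, those with no negated variable.

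A clause $\neg u\vee u'$ is called an \textit{implication} and is written $u\to u'$. For $Z\subseteq V$, let $\pos(Z)$ be the weight of the positive clauses that contain a variable of $Z$. Let $\ent(Z)$ be the weight of the implications $u\to u'$ with $u\notin Z$ and $u'\in Z$. A clause that is satisfied by $Y$ and falsified by $Y\setminus Z$ is of one of these two kinds, so
\begin{equation}\label{eq:reset}
\cost(Y\setminus Z)\le\cost(Y)+\pos(Z)+\ent(Z).
\end{equation}
A \textit{wall} is a partition $(A,Z,U)$ of $V$, with possibly empty parts, such that $\Delta$ has no edge between $A$ and $U$ and $\pos(Z)+\ent(Z)\le6B/L$.

Walks in $\Delta$ are allowed to stay at a vertex. A \textit{change} of $Y$ on a walk is a step with exactly one end in $Y$. The next lemma says that we can travel towards any vertex, seeing few changes, until we arrive or meet a wall. It combines the alternating layers of Thorup \cite{Thorup} with a duality between paths and nested separators, which Fomin et al.\ \cite{FLMPPS} also derive from a minimum cost flow. The averaging at the end is similar to Karger's use of tree packings \cite{Karger}.

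\begin{lemma}\label{lem:wall}
Given a non-empty set $R\subseteq V$ and a vertex $v$, one can compute in polynomial time a wall $(A,Z,U)$ with $R\subseteq A$, and $O(n)$ walks from $R$ to $v$. Each walk has at most $2n$ vertices and a distinguished prefix, called its head, and the following hold.
\begin{itemize}
\item The part of each walk after its head avoids $A$.
\item For every $Y$ with $\cost(Y)\le B$, one of the walks has at most $7L$ changes of $Y$ on its head.
\end{itemize}
\end{lemma}

\begin{proof}
We build a network on the nodes $(u,+)$ and $(u,-)$, for $u\in V$, and a source $s$. It has three kinds of arcs.
\begin{itemize}
\item For $r\in R$, an arc from $s$ to $(r,+)$, of cost $0$ and infinite capacity.
\item \textit{Paid} arcs, of cost $1$ and infinite capacity, in both directions between any two distinct nodes whose variables are equal or adjacent in $\Delta$.
\item For each implication $u\to u'$ of weight $w$, two \textit{free} arcs of cost $0$ and capacity $Lw$, one from $(u,+)$ to $(u',+)$ and one from $(u',-)$ to $(u,-)$.
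\end{itemize}
Compute a minimum cost flow of value $B$ from $s$ to $(v,+)$, together with an integral optimal dual solution $\pi$ with $\pi(s)=0$. By complementary slackness, an unsaturated arc $pq$ of cost $\kappa$ has $\pi(q)\le\pi(p)+\kappa$, and an arc carrying flow has $\pi(q)\ge\pi(p)+\kappa$. In particular $\pi(r,+)\le0$ for $r\in R$, and $\pi$ differs by at most $1$ between the ends of a paid arc.

Let $j\geq0$. No flow enters the set $\{p:\pi(p)\le j\}$, so at most $B$ units leave it. Every free arc leaving it is saturated. Hence
\begin{equation}\label{eq:cut}
\text{the implications with a free arc leaving $\{p:\pi(p)\le j\}$ have total weight at most $B/L$.}
\end{equation}
For $0\le j<L$, put
\[
A_j=\{u:\pi(u,+)\le j\},\qquad U_j=\{u:\pi(u,-)\ge j+2\},\qquad Z_j=V\setminus(A_j\cup U_j).
\]
The paid arcs show that $A_j$ and $U_j$ are disjoint and non-adjacent. Also $R\subseteq A_j$.

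Consider an implication $u\to u'$ with $u'\in Z_j$. If $u\in A_j$, then $\pi(u,+)\le j<\pi(u',+)$. If $u\in U_j$, then $\pi(u',-)\le j+1<\pi(u,-)$. Applying \eqref{eq:cut} to $j$ and to $j+1$ gives $\ent(Z_j)\le2B/L$. Moreover, $u\in Z_j$ implies $\pi(u,+)\in\{j+1,j+2\}$. So each variable is in at most two of the $Z_j$, and $\sum_j\pos(Z_j)\le4B$. For some $j$ the triple $(A_j,Z_j,U_j)$ is therefore a wall, and we output it.

Decompose the flow into $O(n)$ paths and cycles, and ignore the cycles. Each path, without $s$, projects to a walk from $R$ to $v$. Along the path, $\pi$ starts at $0$, never decreases, and increases on each paid arc. Let the head be the longest prefix on which $\pi\le L$. It contains at most $L$ paid arcs. If a node of a variable $u$ comes after the head, then $\pi(u,+)\ge L>j$, so $u\notin A_j$.

Finally, let $\cost(Y)\le B$, and call a free arc \textit{bad} if $Y$ falsifies its implication. The bad arcs have total capacity at most $2LB$, and the paths have total value $B$. So some path contains at most $2L$ bad arcs. The paid arcs split its head into at most $L+1$ pieces, each of constant sign. On a piece of sign $+$, every step leaving $Y$ is bad. On a piece of sign $-$, every step entering $Y$ is bad. A piece with $b$ bad arcs thus has at most $2b+1$ changes. The head has at most $4L+(L+1)+L\le7L$ changes.
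\end{proof}

The walks given by Lemma \ref{lem:wall} for different vertices need not form a tree. We therefore need a version of the Lipton--Tarjan separator \cite{LT} for arbitrary walks.

\begin{lemma}\label{lem:sep}
Let $r\in V$ and, for each $v\in V$, let $Q_v$ be a walk from $r$ to $v$ in $\Delta$. There is a face $abc$ such that every component of $\Delta-V(Q_a\cup Q_b\cup Q_c)$ has at most $n/2$ vertices.
\end{lemma}

\begin{proof}
Suppose that each face $t=abc$ leaves a component $K_t$ with more than $n/2$ vertices. For an edge $e=ab$, the graph $\Delta-V(Q_a\cup Q_b)$ then has a unique such component $K_e$, and $K_e$ contains $K_t$ for both faces $t$ at $e$.

Fix a face $t_0$. Let $C_e$ be the sum modulo $2$ of $e$ and the edges of $Q_a$ and $Q_b$. All degrees in $C_e$ are even, so $C_e$ is the boundary of a unique set of faces not containing $t_0$. Let $\chi_e$ be the indicator function of this set. No edge of $C_e$ meets the connected graph $K_e$. Hence $\chi_e$ takes a single value $\beta(e)$ on all faces incident with a vertex of $K_e$.

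For a face $t=abc$, the sum $C_{ab}+C_{bc}+C_{ca}$ is the boundary of $t$. So, modulo $2$, the function $\chi_{ab}+\chi_{bc}+\chi_{ca}$ is the indicator of $\{t\}$ if $t\ne t_0$, and of the complement of $\{t_0\}$ if $t=t_0$. Evaluate it on a face incident with a vertex of $K_t$, which cannot be $t$. We find that $\beta(ab)+\beta(bc)+\beta(ca)$ is odd if and only if $t=t_0$. The sum of these numbers over all faces is then odd, although it counts each edge twice.
\end{proof}

\section{Proof of the main theorems}

\subsection{Planar formulas}

We keep the notation of Section \ref{sec:walls}. The following lemma is the branching step of the algorithm.

\begin{lemma}\label{lem:branch}
In time $n^{O(L)}$ times a polynomial in the size of the formula, one can list $n^{O(L)}$ pairs $(S,X)$ with $X\subseteq S\subseteq V$ such that:
\begin{itemize}
\item for each pair, every component of $\Delta-S$ has at most $n/2$ vertices;
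\item for some pair, there is an assignment $Y'$ with $Y'\cap S=X$ whose cost exceeds the optimum by at most $24B/L$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a vertex $r$. We maintain a set $R\ni r$ that is connected in $\Delta$, and a wall $(A_0,Z_0,U_0)$, such that
\[
R\subseteq A_0\cup Z_0\cup\{r\}\quad\text{and}\quad|A_0|\le n/2.
\]
Initially $R=\{r\}$ and the wall is $(\emptyset,\emptyset,V)$. Apply Lemma \ref{lem:wall} to $R$ and each vertex $v$, and let $(A_v,Z_v,U_v)$ be the resulting wall. If $|U_v|>n/2$ for some $v$, take this wall as $(A_0,Z_0,U_0)$, replace $R$ by the component of $\Delta-U_v$ containing $R$, and start again. The invariant is preserved. The set $R$ grows strictly, because it has a neighbour and none of its neighbours is in $U_v$. So after fewer than $n$ rounds we have $|U_v|\le n/2$ for all $v$.

Now choose a face $abc$ of $\Delta$, and one of the computed walks for each of $a,b,c$. Let $Z^*=Z_0\cup Z_a\cup Z_b\cup Z_c$, and let $S$ consist of $r$, the set $Z^*$, and the vertices of the three heads. Choose a truth value for $r$, and truth values along each head with at most $7L$ changes. If these values are consistent, let $X$ be the set of vertices outside $Z^*$ that are chosen to be true. We list $(S,X)$ if it satisfies the first item. A head has at most $2n$ vertices, so there are $n^{O(L)}$ choices in total.

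Let $Y$ be an optimal assignment, so that $\cost(Y)\le B$. For each $v$, select a walk with at most $7L$ changes of $Y$ on its head. Extend it inside $R$ to a walk $Q_v$ that starts at $r$. Let $abc$ be the face given by Lemma \ref{lem:sep}, and consider the choice of this face, the selected walks, and the values of $Y$. The assignment $Y'=Y\setminus Z^*$ satisfies $Y'\cap S=X$. Four applications of \eqref{eq:reset} give $\cost(Y')\le\cost(Y)+24B/L$.

It remains to check that this pair is listed. A component $K$ of $\Delta-S$ lies on one side of each of the four walls. If it is contained in $A_0$, $U_a$, $U_b$ or $U_c$, then it has at most $n/2$ vertices. Otherwise $K\subseteq U_0\cap A_a\cap A_b\cap A_c$. In that case $K$ avoids $R$, the three heads, and the parts of the three walks after their heads. So $K$ avoids $Q_a\cup Q_b\cup Q_c$, and $|K|\le n/2$ by the choice of the face.
\end{proof}

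\begin{proof}[Proof of Theorem \ref{thm:sat}]
Let $n_0\geq3$ be the number of variables of the input, and put $L=\lceil400\eps^{-1}\log_2n_0\rceil$. Define $\alpha_j=(1+192/L)^{j-1}$. For $j\le\lceil\log_2n_0\rceil$ we have $\alpha_j\le e^{0.48\eps}\le1+\eps\le2$. We give a recursive algorithm with ratio $\alpha_j$ on planar formulas with at most $2^j$ variables. Formulas with at most two variables are solved directly.

For a larger formula, with optimum $\omega$, we start from any assignment and improve it in rounds. If its cost $B$ is zero, we return it. Otherwise we negate variables so that the current assignment is $\emptyset$, and apply Lemma \ref{lem:branch}. For each pair $(S,X)$, we fix the variables of $S$ according to $X$. What remains is a constant, plus a planar formula with at most $2^{j-1}$ variables for each component of $\Delta-S$. We solve these formulas recursively. The best assignment found over all pairs has a cost $B'$ with
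\[
B'\le\alpha_{j-1}(\omega+24B/L).
\]
If $B'\le B/2$, we start a new round from this assignment. Otherwise we return it. In that case $B<2B'$, so $B'\le\alpha_{j-1}\omega+96B'/L$. Since $96/L\le1/2$, this gives $B'\le(1+192/L)\alpha_{j-1}\omega=\alpha_j\omega$.

Each new round halves an integer cost, so a call makes $O(N)$ rounds. Each round makes $n_0^{O(L)}$ recursive calls, and the recursion has depth $O(\log n_0)$. The running time is $N^{O(L\log n_0)}=N^{O(\eps^{-1}\log^2N)}$.
\end{proof}

\subsection{Reducing to planar formulas}

We return to disjoint paths. The choice of a rounding is Boolean, but admissibility involves all the faces around a vertex and does not directly give a planar formula. We will impose a stronger condition, which an optimal rounding still satisfies.

\begin{lemma}\label{lem:formula}
Let $\varphi$ be a flow, and let $x^*$ be a minimiser of $c$ that is admissible. One can construct in polynomial time a planar formula and a constant $c_0\geq0$ such that:
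\begin{itemize}
\item every assignment of cost less than $M$ yields an admissible rounding $y$ of $x^*$, with $c(y)$ equal to this cost plus $c_0$;
\item if $\varphi$ is homologous to $\psi_{\mathcal P}$ for an optimal solution $\mathcal P$, then some assignment has cost $\OPT-c_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We create a variable for each face whose value is a midpoint. It selects one of the two ends, so that assignments of these variables correspond to roundings. The term of an edge $e$ in the first sum of $c$ depends on at most two variables. If it depends on none, we add it to $c_0$. Otherwise, for each assignment of its variables, we add the clause that forbids this assignment, with the value of the term as its weight. Clauses of weight zero are omitted.

Consider a non-terminal vertex $v$ and its corner values under $x^*$, which are pairwise at distance at most $1$. If none is a midpoint, rounding changes nothing. If exactly one midpoint occurs, then the other values are ends of its edge, and every rounding is admissible at $v$.

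Suppose that at least two distinct midpoints occur, and call $v$ \textit{critical}. The edges of $T$ that carry these midpoints are pairwise adjacent, so they have a common end $o$. Every corner value that is a vertex is an end of all these edges, and thus equals $o$. A \textit{run} is a maximal cyclic interval of corners of $v$ whose values under $x^*$ are the same midpoint. A corner is \textit{out} in a rounding if its value is different from $o$. For a corner in a run, this event is a literal. Other corners are never out. We impose the following condition, which implies admissibility at $v$:
\begin{equation}\label{eq:run}
\text{at most one run of $v$ contains a corner that is out.}
\end{equation}

Let $I_1,\dots,I_p$ be the runs in cyclic order. We add variables $a_1,\dots,a_p,b_1,\dots,b_p$ and the following clauses, each of weight $M$:
\begin{itemize}
\item for each corner of $I_j$, the clause saying that if this corner is out then $a_j$ is true;
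\item $\neg a_j\vee b_j$ for each $j$;
\item $\neg b_{j-1}\vee b_j$ and $\neg b_{j-1}\vee\neg a_j$ for each $j\geq2$.
\end{itemize}
These clauses forbid two of the $a_j$ from being true, and they can all be satisfied exactly when \eqref{eq:run} holds. This proves the first item.

To see that the formula is planar, draw the dual graph of $G$, and join each vertex of $G$ to the dual vertices of its faces, once through each corner. This gives a plane graph. Replace each critical vertex by a small disc. Put $a_1,\dots,a_p$ in order on its boundary and the path $b_1\cdots b_p$ inside. The edges $a_jb_j$ and $b_{j-1}a_j$ can be drawn without crossings. The edges coming from the corners of $I_j$ can all end at $a_j$, because the runs are disjoint intervals. The resulting drawing contains the graph of the formula.

Suppose finally that $\varphi$ is homologous to $\psi_{\mathcal P}$ for an optimal solution $\mathcal P$. By Lemmas \ref{lem:extract} and \ref{lem:persist}, some rounding $y$ has $c(y)\le\OPT$. It is admissible, so the edges with $\varphi^y(e)\neq1$ have total length at most $\OPT$ and contain a solution. All lengths are positive, so these edges are exactly those of an optimal solution, and $c(y)=\OPT$. In particular, each vertex is incident with at most two of them.

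At a critical vertex, the corner values under $y$ therefore change at most twice in cyclic order. So they take at most two values, each on a cyclic interval. One of these values is $o$, since two corners that had distinct midpoints would be at distance $2$ if both were out. The corners that are out thus form an interval and share a value $o'$. Under $x^*$ they all have the midpoint of $oo'$ as their value, so they belong to one run. Hence \eqref{eq:run} holds, and $y$ extends to an assignment of cost $\OPT-c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
For each flow listed by Lemma \ref{lem:enum}, we compute $x^*$ by Lemma \ref{lem:relax}. If $x^*$ is admissible, we apply Theorem \ref{thm:sat} to the formula of Lemma \ref{lem:formula}. If the assignment obtained has cost less than $M$, we extract a solution by Lemma \ref{lem:extract}. We return the shortest solution found, and report that there is none if none was found. There are $n^{O(f^2)}$ flows and each formula has polynomial size, which gives the running time.

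Suppose that a solution exists, and consider a listed flow homologous to $\psi_{\mathcal P}$ for an optimal solution $\mathcal P$. Then $c(x^*)\le\OPT\le\ell(E)$, so $x^*$ is admissible. The assignment obtained has cost at most $(1+\eps)(\OPT-c_0)\le2\ell(E)<M$. It yields a solution of length at most $c_0+(1+\eps)(\OPT-c_0)\le(1+\eps)\OPT$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMM}
A.~Agarwal, M.~Charikar, K.~Makarychev, and Y.~Makarychev.
\newblock $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems.
\newblock In {\em STOC}, pages 573--581, 2005.

\bibitem{Baker}
B.~S. Baker.
\newblock Approximation algorithms for NP-complete problems on planar graphs.
\newblock {\em Journal of the ACM}, 41(1):153--180, 1994.

\bibitem{BH}
A.~Björklund and T.~Husfeldt.
\newblock Shortest two disjoint paths in polynomial time.
\newblock {\em SIAM Journal on Computing}, 48(6):1698--1710, 2019.

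\bibitem{BNZ}
G.~Borradaile, A.~Nayyeri, and F.~Zafarani.
\newblock Towards single face shortest vertex-disjoint paths in undirected planar graphs.
\newblock In {\em ESA}, 2015. arXiv:1507.05980.

\bibitem{CS}
É.~Colin de Verdière and A.~Schrijver.
\newblock Shortest vertex-disjoint two-face paths in planar graphs.
\newblock {\em ACM Transactions on Algorithms}, 7(2), Article 19, 2011.

\bibitem{DIKM}
S.~Datta, S.~Iyer, R.~Kulkarni, and A.~Mukherjee.
\newblock Shortest $k$-disjoint paths via determinants.
\newblock In {\em FSTTCS}, 2018. arXiv:1802.01338.

\bibitem{FLMPPS}
F.~V. Fomin, D.~Lokshtanov, D.~Marx, Ma.~Pilipczuk, Mi.~Pilipczuk, and S.~Saurabh.
\newblock Subexponential parameterized algorithms for planar and apex-minor-free graphs via low treewidth pattern covering.
\newblock {\em SIAM Journal on Computing}, 51(6), 2022.

\bibitem{Hirai}
H.~Hirai.
\newblock L-extendable functions and a proximity scaling algorithm for minimum cost multiflow problem.
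\newblock {\em Discrete Optimization}, 18:1--37, 2015.

\bibitem{HP}
H.~van der Holst and J.~C. de Pina.
\newblock Length-bounded disjoint paths in planar graphs.
\newblock {\em Discrete Applied Mathematics}, 120:251--261, 2002.

\bibitem{Karger}
D.~R. Karger.
\newblock Minimum cuts in near-linear time.
\newblock {\em Journal of the ACM}, 47(1):46--76, 2000.

\bibitem{KM}
S.~Khanna and R.~Motwani.
\newblock Towards a syntactic characterization of PTAS.
\newblock In {\em STOC}, pages 329--337, 1996.

\bibitem{KS}
Y.~Kobayashi and C.~Sommer.
\newblock On shortest disjoint paths in planar graphs.
\newblock {\em Discrete Optimization}, 7(4):234--245, 2010.

\bibitem{KTZ}
V.~Kolmogorov, J.~Thapper, and S.~Živný.
\newblock The power of linear programming for general-valued CSPs.
\newblock {\em SIAM Journal on Computing}, 44(1):1--36, 2015.

\bibitem{LT}
R.~J. Lipton and R.~E. Tarjan.
\newblock A separator theorem for planar graphs.
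\newblock {\em SIAM Journal on Applied Mathematics}, 36(2):177--189, 1979.

\bibitem{Lynch}
J.~F. Lynch.
\newblock The equivalence of theorem proving and the interconnection problem.
\newblock {\em ACM SIGDA Newsletter}, 5(3):31--36, 1975.

\bibitem{RS}
N.~Robertson and P.~D. Seymour.
\newblock Graph minors XIII. The disjoint paths problem.
\newblock {\em Journal of Combinatorial Theory, Series B}, 63(1):65--110, 1995.

\bibitem{Sch91}
A.~Schrijver.
\newblock Disjoint homotopic paths and trees in a planar graph.
\newblock {\em Discrete \& Computational Geometry}, 6:527--574, 1991.

\bibitem{Sch94}
A.~Schrijver.
\newblock Finding $k$ disjoint paths in a directed planar graph.
\newblock {\em SIAM Journal on Computing}, 23(4):780--788, 1994.

\bibitem{Thorup}
M.~Thorup.
\newblock Compact oracles for reachability and approximate distances in planar digraphs.
\newblock {\em Journal of the ACM}, 51(6):993--1024, 2004.

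\bibitem{ZX}
J.~Zhao and M.~Xiao.
\newblock Algorithms for minimum-sum disjoint paths in undirected graphs.
\newblock arXiv:2612.20867, 2026.

\end{thebibliography}
\end{document}
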